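\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{cora}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Open Problem}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\Ll}{\mathcal L}
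\newcommand{\M}{\mathcal M}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\sI}{\mathscr I}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\one}{\mathbf 1}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\ad}{ad}

\title[Embeddings into hyperbolic group factors]{Finiteness of embeddings into hyperbolic group factors and applications to II$_1$ factor invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an icc hyperbolic group. We prove that a II$_1$ factor with property (T) has, up to unitary conjugacy, only finitely many embeddings into the amplifications $\Ll(G)^t$ with $t$ bounded. Consequently, if $G$ itself has property (T), then $\Ll(G)$ has trivial fundamental group and finite outer automorphism group, all its unital endomorphisms are automorphisms, and it arises from only finitely many groups. Thus Connes' rigidity conjecture holds for hyperbolic groups up to a finite ambiguity. The main tool is a new deformation: for every hyperbolic group, the multipliers $e^{-t|g|}$ become completely positive in the tracial ultrapower as $t\to0$.
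\end{abstract}

\maketitle

\section{Introduction}

The first rigidity theorem for the group factors $\Ll(G)$ of Murray and von Neumann \cite{MvN43} is due to Connes \cite{Con80}. If $G$ is icc and has property (T), then the fundamental group $\cF(\Ll(G))$ and the outer automorphism group $\Out(\Ll(G))$ are countable. Popa later showed that $G\mapsto\Ll(G)$ is countable-to-one on this class of groups \cite{Pop06}. Much more was expected. Connes conjectured that this map is injective, and Popa conjectured that $\cF(\Ll(G))$ is always trivial. Deformation/rigidity theory confirmed such predictions for certain semidirect and wreath-like products \cite{CDHK20,CIOS22a,CIOS24}, and they have recently been established for lattices with property (T) \cite{OAI26b,OAI26c}.

It is now known that property (T) alone does not turn countability into finiteness. Every countable group is the outer automorphism group of a property (T) group factor \cite{CIOS23b}. Connes' conjecture was disproved by OpenAI and by Zhou, and the construction of OpenAI gives infinitely many property (T) groups with the same factor; see \cite{Zho26}. Suzuki found property (T) factors with nontrivial fundamental group \cite{Suz26}.

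In group theory, the additional hypothesis that yields finiteness is negative curvature. By the method of Bestvina and Paulin \cite{Bes88,Pau91}, infinitely many non-conjugate homomorphisms from a finitely generated group into a hyperbolic group degenerate to a fixed point free action on a real tree, and property (T) forbids such actions. In this paper we prove the corresponding theorem for II$_1$ factors. It applies to all icc hyperbolic groups, and it makes no assumption on the index of the embeddings or on the decay of their Fourier coefficients.

\section{Main results}

Our starting point is a conjecture recorded by Ariza Mejia, Amaraweera, Chifan and Khan.

\begin{conjecture}[{\cite[Section 7]{AMACK25}}]\label{conj}
If $G$ is an icc hyperbolic group, then $\cF(\Ll(G))=\{1\}$.
\end{conjecture}

Even the existence of one such group was left open there. Some rigidity hypothesis is needed, since according to \cite{OAI26a} the free group factors have fundamental group $\mathbb R_{>0}$. On the other hand, the theorems of \cite{OAI26b,OAI26c} cover the icc groups commensurable with uniform lattices in $Sp(n,1)$, $n\geq2$, or $F_{4(-20)}$. For these groups they give W$^*$-superrigidity and describe all finite index bimodules. Their proofs use the ambient Lie group, so they do not apply to general hyperbolic groups with property (T), such as the random groups of \cite{Zuk03}.

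Our main theorem is the following. Embeddings are unital $*$-homomorphisms.

\begin{main}\label{A}
Let $G$ be an icc hyperbolic group, let $\Nn$ be a II$_1$ factor with property (T), and let $T>0$. Then $\Nn$ embeds into $\Ll(G)^t$ for only finitely many $t\in(0,T]$. For each $t$, there are only finitely many embeddings $\Nn\to\Ll(G)^t$ up to unitary conjugacy.
\end{main}

We deduce it from a statement about products. An embedding is \emph{irreducible} if its image has trivial relative commutant.

\begin{main}\label{B}
Let $G=G_1\times\dots\times G_m$ be a product of icc hyperbolic groups, let $\Nn$ be a II$_1$ factor with property (T), and let $T>0$. Then, up to unitary conjugacy, there are only finitely many pairs $(t,\theta)$ with $0<t\leq T$ and $\theta:\Nn\to\Ll(G)^t$ an irreducible embedding.
\end{main}

For a II$_1$ factor $\M$, let $\cF_s(\M)$ be the one-sided fundamental semigroup, that is, the set of $t>0$ such that $\M$ embeds into $\M^t$. Let $\mathcal I(\M)$ be the set of finite Jones indices of subfactors of $\M$.

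\begin{cora}\label{C}
Let $G$ be any icc hyperbolic group with property (T) and put $\M=\Ll(G)$. Then:
\begin{enumerate}
\item $\cF(\M)=\{1\}$;
\item $\Out(\M)$ is finite, and every unital $*$-endomorphism of $\M$ is an automorphism;
\item $\cF_s(\M)$ and $\mathcal I(\M)$ are closed discrete subsets of $[1,\infty)$.
\end{enumerate}
\end{cora}

Part (3) bears on de la Harpe's question about the index sets of property (T) group factors \cite{dlH95}. Without hyperbolicity it fails, as $\cF_s(\Ll(G))$ can then be all of $\mathbb R_{>0}$ \cite{Pro26}. For Conjecture \ref{conj} it is enough that some infinite subgroup has property (T).

\begin{cora}\label{D}
Let $\Gamma$ be an icc subgroup of a hyperbolic group. If $\Gamma$ contains an infinite subgroup with property (T), then $\cF_s(\Ll(\Gamma))\subseteq[1,\infty)$ and $\cF(\Ll(\Gamma))=\{1\}$.
\end{cora}

Applying Theorem \ref{B} to comultiplications, we obtain Connes' rigidity conjecture for hyperbolic groups up to a finite ambiguity. Nothing is assumed about the second group.

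\begin{main}\label{E}
Let $G$ be an icc hyperbolic group with property (T), or a finite product of such groups. Then, up to isomorphism, there are only finitely many groups $H$ with $\Ll(H)\cong\Ll(G)$. More generally, for every $T>0$ there are only finitely many groups $H$ such that $\Ll(H)\cong\Ll(G)^t$ for some $t\leq T$.
\end{main}

This also answers the question in \cite[Section 7]{AMACK25} on commensurable hyperbolic groups with non-stably isomorphic factors; see Corollary \ref{commens}. We stress that these are finiteness theorems. They give no explicit bounds, they do not assert that $H\cong G$, and they do not decide whether $\cF_s(\Ll(G))=\mathbb N$.

\vskip 0.07in
The argument of Bestvina and Paulin has two steps. The rescaled word metrics converge to a tree metric, which is conditionally negative definite. Property (T) then gives a fixed point in the tree, and hence a better base point in the group.

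For the first step we need positivity of the multipliers $u_g\mapsto e^{-t|g|}u_g$. Ozawa proved that they are uniformly completely bounded \cite{Oza07}. If $G$ is infinite with property (T), they are not completely positive for any small $t>0$. We show that this defect is invisible to the trace in the limit.

\begin{main}\label{F}
Let $G$ be any hyperbolic group with a word length $|\cdot|$, let $\omega$ be a free ultrafilter on $\mathbb N$, and let $t_n>0$ tend to $0$. Then the multipliers $u_g\mapsto e^{-t_n|g|}u_g$ define a unital completely positive map on the tracial ultrapower $\Ll(G)^\omega$.
\end{main}

The proof, in Section \ref{sec:pos}, splits operators into an even and an odd part at infinity. A mass transport argument shows that the product of two odd operators is even. This is a noncommutative form of the fact that almost every point of a tripod has only two sides. It is related in spirit to the duplicity and oddity theorems of Hebisch, Kuhn and Steger for free groups \cite{HKS19}, and to the Cotlar identity of Mei and Ricard \cite{MR17}, although we use neither. The second step is carried out in Section \ref{sec:fin}. There, cutting words replaces taking midpoints, and a uniform form of the Akemann--Ostrand property \cite{AO75} produces the new base point.

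\section{Preliminaries on groups}

\subsection{Intervals and weights}\label{sec:int}
Let $G$ be a hyperbolic group with a left invariant word metric $d$, and put $|p|=d(1,p)$. The Gromov product is
\[(p|q)_a=\tfrac12\big(d(a,p)+d(a,q)-d(p,q)\big),\qquad (p|q)=(p|q)_1.\]
Its values are nonnegative half-integers, by which we mean elements of $\frac12\mathbb Z$. Fix an integer $\delta\geq1$ such that
\begin{equation}\label{hyp}
(p|r)\geq\min\{(p|q),(q|r)\}-\delta\qquad\text{for all }p,q,r\in G.
\end{equation}
Let $I(p,r)=\{a:(p|r)_a=0\}$ be the set of points lying on some geodesic from $p$ to $r$. We use three standard facts.
\begin{enumerate}
\item[(a)] If $a\in I(1,p)$, $a'\in I(1,q)$ and $|a|=|a'|\leq(p|q)+\frac12$, then $d(a,a')\leq4\delta+1$.
\item[(b)] Every point of $I(1,p)$ of length $\lceil(p|q)\rceil$ is within $4\delta+1$ of $I(p,q)$.
\item[(c)] For fixed $k$, the sets $\{a:(p|r)_a\leq k,\ |d(a,r)-j|\leq1\}$ have diameter bounded independently of $p,r,j$.
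\end{enumerate}
Indeed, (a) follows by using \eqref{hyp} twice, (b) is (a) with base point $p$, and (c) follows from (a) and (b). By (c), the number of $a$ with $(p|r)_a\leq k$ and $d(a,r)\leq R$ is $O_k(R+1)$. In particular the number of all $a$ with $(p|r)_a\leq k$ is $O_k(d(p,r)+1)$.

Put $w_a(p,r)=0$ if $a\notin I(p,r)$, and otherwise
\[w_a(p,r)=\big|\{a'\in I(p,r):d(a',r)=d(a,r)\}\big|^{-1}.\]
Write $w=w_1$. Then $w_{ga}(gp,gr)=w_a(p,r)=w_a(r,p)$, and
\begin{equation}\label{level}
\sum_{a:\,d(a,r)=j}w_a(p,r)=1\qquad\text{for every integer }0\leq j\leq d(p,r).
\end{equation}

\subsection{Factorization of kernels}
The next two lemmas are variants of results in \cite{Oza07}. We prove them because we need to know where the factors are supported.

\begin{lemma}\label{types}
There are constants $C_0,K$ with the following property. For every half-integer $k>0$ there are a finite set $\Sigma_k$, points $a_\sigma\in G$ for $\sigma\in\Sigma_k$, a map $\sigma_k:\{p:|p|\geq k\}\to\Sigma_k$ and a $0$--$1$ matrix $\Theta_k$ on $\Sigma_k$ such that
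\[\one_{(p|q)\geq k}=\Theta_k(\sigma_k(p),\sigma_k(q))\qquad\text{whenever }|p|,|q|\geq k.\]
Each row and each column of $\Theta_k$ has at most $C_0$ nonzero entries. If $\sigma=\sigma_k(p)$ or $\Theta_k(\sigma,\sigma_k(p))=1$, then $d(a_\sigma,p)\leq|p|-k+2K$.
\end{lemma}

\begin{proof}
Let $j=\lceil k\rceil$ and $K=9\delta+2$. For $|p|\geq k$, fix a geodesic from $1$ to $p$ and let $a(p)$ be its point of length $j$. Put $h_p(x)=|p|-d(x,p)$, so that
\[h_p(x)+h_q(x)=2(p|q)-2(p|q)_x.\]
We claim that $(p|q)\geq k$ if and only if $h_p(x)+h_q(x)\geq2k$ for some $x$ within $K$ of both $a(p)$ and $a(q)$. Sufficiency is clear. Suppose $(p|q)\geq k$, so that $d(a(p),a(q))\leq4\delta+1$ by (a). If $(p|q)\geq j+\delta$, let $x$ be the point of length $j+\delta$ on the geodesic chosen for $p$. Then $h_p(x)=j+\delta$ and $h_q(x)=2(x|q)-|x|\geq j-\delta$. If $(p|q)<j+\delta$, then (b) gives $x\in I(p,q)$ within $5\delta+1$ of $a(p)$, and $h_p(x)+h_q(x)=2(p|q)$. This proves the claim.

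Let $\sigma=\sigma_k(p)$ consist of the point $a_\sigma=a(p)$ and the restriction of $h_p$ to the $K$-ball around it, and let $\Sigma_k$ be the range of $\sigma_k$. The claim defines $\Theta_k$, and $\Theta_k(\sigma,\sigma')=1$ forces $d(a_\sigma,a_{\sigma'})\leq2K$. The function $h_p$ is integer valued and $1$-Lipschitz, with $h_p(a(p))=j$. So the number of $\sigma\in\Sigma_k$ with a given $a_\sigma$ is bounded independently of $k$. All assertions follow.
\end{proof}

A function on $G^l$ is \emph{simple} if there is a finite partition of $G$ such that the function is constant on each product of parts. Simple functions are stable under pointwise operations and translations. For fixed $a$, the function $p\mapsto|p|-d(a,p)$ is simple. By Lemma \ref{types}, so are the kernels
\[\chi_k(p,q)=\one_{(p|q)\leq k}.\]
Together with (c), this shows that every $w_a$ is simple.

On a product $G_1\times\dots\times G_m$ of hyperbolic groups we always use the sum of the word metrics.

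\begin{lemma}\label{factor}
Let $G$ be a product of $m$ hyperbolic groups. There is a constant $C$ such that the following hold, with $\sigma$ running over a countable set.
\begin{enumerate}
\item For $\operatorname{Re}z>0$ one can write $e^{-zd(p,q)}=\sum_\sigma\beta^-_\sigma(p)\beta^+_\sigma(q)$, where $\sum_\sigma|\beta_\sigma^\pm(p)|^2\leq C(|z|/\operatorname{Re}z)^m$ for all $p$.
\item For $1\leq s\leq L$ there are points $a_\sigma\in G$ and real functions $\beta^\pm_\sigma$ with $\sum_\sigma|\beta^\pm_\sigma(p)|^2\leq Cs^m$ for all $p$, such that
\[e^{-sd(p,q)/L}=\sum_\sigma\beta^-_\sigma(p)\,\beta^+_\sigma(q)\,e^{-(s-1)(d(a_\sigma,p)+d(a_\sigma,q))/L}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
By taking tensor products we may assume $m=1$. With $c_k=e^{2kz}(1-e^{-z})$ and $k$ running over the positive half-integers,
\[e^{-zd(p,q)}=e^{-z|p|}e^{-z|q|}\Big(1+\sum_{k}c_k\one_{(p|q)\geq k}\Big).\]
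Use the index set $\{0\}\sqcup\bigsqcup_k\Sigma_k$. Put $a_0=1$ and $\beta_0^\pm(p)=e^{-z|p|}$. For $\sigma\in\Sigma_k$ let $\beta^\pm_\sigma(p)=0$ if $|p|<k$, and otherwise
\[\beta^-_\sigma(p)=c_k^{1/2}e^{-z|p|}\one_{\sigma_k(p)=\sigma},\qquad\beta^+_\sigma(p)=c_k^{1/2}e^{-z|p|}\Theta_k(\sigma,\sigma_k(p)).\]
For given $p$, $k$ and sign, at most $C_0$ of these numbers are nonzero, and each has squared modulus at most $|1-e^{-z}|e^{-2(|p|-k)\operatorname{Re}z}$. Since $|1-e^{-z}|/(1-e^{-\operatorname{Re}z})\leq|z|/\operatorname{Re}z$, summing over $k\leq|p|$ gives (1).

For (2), take $z=s/L$ and multiply $\beta_\sigma^\pm(p)$ by $e^{(s-1)d(a_\sigma,p)/L}$. By the last assertion of Lemma \ref{types}, the new sums of squares are at most $1+C_0e^{4K}\frac sL\sum_{i\geq0}e^{-i/L}\leq1+2C_0e^{4K}s$.
\end{proof}

\section{Preliminaries on von Neumann algebras}

\subsection{Multipliers}\label{sec:mult}
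Let $G$ be a product of $m$ hyperbolic groups and let $(\B,\Tr)$ be a von Neumann algebra with a normal semifinite faithful trace. We view elements of $\A=\B\vt\mathbb B(\ell^2G)$ as matrices $X(p,q)$ over $\B$, and also write $\Tr$ for the product trace on $\A$. The group acts on $\A$ by $\alpha_g(X)(p,q)=X(g^{-1}p,g^{-1}q)$.

We identify $\B\vt\Ll(G)$ with the fixed point algebra $\A^G$, by sending $x=\sum_gx_g\otimes u_g$ to the matrix $x(p,q)=x_{p^{-1}q}$. Its trace is $\tau(x)=\Tr(x(1,1))$, and an element $\xi$ of its $L^2$-space is identified with the column $\xi(\cdot,1)$. The \emph{support} of $x$ is $\{g:x_g\neq0\}$. For $L\geq1$ and a bounded function $f$ on $[0,\infty)$, let $f(D_L)$ be the multiplier $x_g\mapsto f(|g|/L)x_g$. The following is known; see \cite{Oza07,MdlS17}.

\begin{lemma}\label{cb}
Let $f(t)=e^{-st}$ with $s>0$, or let $f\in C_c^\infty[0,\infty)$. Then the Schur multiplier $f(d(p,q)/L)$ is completely bounded on $\A$, uniformly in $L$ and $\B$. Its restriction $f(D_L)$ to $\B\vt\Ll(G)$ is uniformly bounded for both $\|\cdot\|_\infty$ and $\|\cdot\|_1$.
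\end{lemma}

\begin{proof}
For exponentials use Lemma \ref{factor}(1). If $f\in C_c^\infty[0,\infty)$, Fourier inversion for a compactly supported smooth extension of $e^tf(t)$ gives $f(t)=\int h(y)e^{-(1+iy)t}\,dy$ with $h$ rapidly decreasing. So Lemma \ref{factor}(1) applies again. The $L^1$ bound follows by duality.
\end{proof}

\begin{lemma}\label{cut}
Let $\B=\mathbb B(\ell^2\mathbb N)$ and $1\leq s\leq L$. There are operators $V^\pm$ on $L^2(\B\vt\Ll(G))$ with $\|V^\pm\|^2\leq Cs^m$ such that, for all $x\in\B\vt\Ll(G)$ and all vectors $\xi,\eta$,
\[\langle e^{-sD_L}(x)\,\xi,\eta\rangle=\langle x\,e^{-(s-1)D_L}V^+\xi,\ e^{-(s-1)D_L}V^-\eta\rangle.\]
\end{lemma}

\begin{proof}
With the data of Lemma \ref{factor}(2), send a column $\xi$ to the family of columns $(V^\pm\xi)_\sigma(q)=\beta^\pm_\sigma(a_\sigma q)\xi(a_\sigma q)$. The identity follows from $x(a_\sigma p,a_\sigma q)=x(p,q)$. The index $\sigma$ can be absorbed into $L^2(\B)$, which is isomorphic to its countable multiples as a left $\B$-module.
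\end{proof}

The next lemma is the form of the Akemann--Ostrand property that we need. What matters is that the constant does not depend on $R$.

\begin{lemma}\label{AO}
Let $G$ be hyperbolic and let $R>2\delta$ be an integer. Let $y,\xi\in L^2(\B\vt\Ll(G))$, with $\xi$ supported on $\{|g|>5R\}$. Then there are $Y,\Xi\in L^2(\A)$ such that $\|Y\|_2\|\Xi\|_2\leq C\|y\|_2\|\xi\|_2$, with $C$ depending only on $G$, and
\[\langle xyz,\xi\rangle=\langle xYz,\Xi\rangle\]
for all $x,z\in\B\vt\Ll(G)$ supported on $\{|g|\leq R\}$.
\end{lemma}

\begin{proof}
Put
\[\Xi(p,o)=R^{-1}w(p,o)\one_{2R\leq|p|<3R}\,\xi(p,o),\qquad Y(q,r)=\chi_{2\delta}(q,r)\one_{|q|\leq4R}\,y(q,r).\]
By \eqref{level}, the scalar weight in $\Xi$ sums to $1$ over each $G$-orbit of pairs at distance more than $5R$. Hence $\|\Xi\|_2^2\leq R^{-1}\|\xi\|_2^2$, and $\langle xyz,\xi\rangle=\sum_{p,o}\langle(xyz)(p,o),\Xi(p,o)\rangle$. By (c), $\|Y\|_2^2=O(R)\|y\|_2^2$.

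Suppose $\Xi(p,o)\neq0$, $d(p,q)\leq R$ and $d(r,o)\leq R$. Then $(p|o)=0$ and $|p|,|o|\geq2R$, so $(p|q),(r|o)\geq R>2\delta$. Using \eqref{hyp} twice gives $(q|r)\leq2\delta$. Also $|q|\leq4R$. Thus $(xYz)(p,o)=(xyz)(p,o)$ whenever $\Xi(p,o)\neq0$.
\end{proof}

We also use a consequence of an interpolation theorem of Haagerup and Pisier \cite{Pis95}, for which we give a direct proof.

\begin{lemma}\label{rowcol}
Let $x_1,\dots,x_l$ belong to a semifinite von Neumann algebra $(\A,\Tr)$, and assume that $\xi\mapsto\sum_jx_j\xi x_j^*$ has norm at most $\kappa^2$ on $L^2(\A)$. Then $x_j=x_j'+x_j''$ with $\|\sum_jx_j'x_j'^*\|\leq\kappa^2$ and $\|\sum_jx_j''^*x_j''\|\leq\kappa^2$.
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem, it suffices to show $|\sum_j\Tr(x_j^*\phi_j)|\leq\kappa$ whenever $\phi_j\in L^1(\A)$ and both $a=(\sum\phi_j\phi_j^*)^{1/2}$ and $b=(\sum\phi_j^*\phi_j)^{1/2}$ have trace at most $1$. Let $e,f$ be the spectral projections of $a,b$ for $[1/n,n]$, and put $\psi_j=a^{-1/4}e\phi_jfb^{-1/4}$. By the Cauchy--Schwarz inequality,
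\[\sum_j\|\psi_j\|_2^2=\sum_j\langle a^{-1/2}e\phi_jf,\,e\phi_jfb^{-1/2}\rangle\leq(\Tr a\,\Tr b)^{1/2}\leq1.\]
Moreover $\sum_j\|a^{1/4}x_jb^{1/4}\|_2^2=\langle\sum_jx_jb^{1/2}x_j^*,a^{1/2}\rangle\leq\kappa^2$. Hence $|\sum_j\Tr(x_j^*e\phi_jf)|\leq\kappa$. Let $n\to\infty$.
\end{proof}

\subsection{Property (T) and irreducible embeddings}\label{sec:T}
Let $\Nn$ be a II$_1$ factor with property (T). By \cite[Proposition 1]{CJ85}, there are a finite set $F\subset\Nn$ and a constant $C$ such that, in every Hilbert $\Nn$-bimodule, the distance from any vector $\xi$ to the central vectors is at most $C\max_{u\in F}\|u\xi-\xi u\|$. We may take $F$ to be a symmetric set of unitaries containing $1$.

Let $\Lambda$ be the group generated by $F$, and let $\nu^k$ be the $k$-th convolution power of the uniform probability measure on $F$. There is then $\rho\in(0,1)$ such that, in every $\Nn$-bimodule,
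\begin{equation}\label{gap}
\Big\|\int v\xi v^*\,d\nu^k(v)-P_c\xi\Big\|\leq\rho^k\|\xi\|,
\end{equation}
where $P_c$ is the projection onto the central vectors.

Let $G=G_1\times\dots\times G_m$ be a product of icc hyperbolic groups and put $\tM=\mathbb B(\ell^2\mathbb N)\vt\Ll(G)$. We regard an embedding $\Nn\to\Ll(G)^t$ as a $*$-homomorphism $\theta:\Nn\to\tM$ with $\tau(\theta(1))=t$. Its \emph{conjugates} are the maps $U^*\theta(\cdot)U$, where $U\in\tM$ is a partial isometry with $UU^*=\theta(1)$. Let
\[\A_i=\mathbb B(\ell^2\mathbb N)\vt\Ll\big(\textstyle\prod_{j\neq i}G_j\big)\vt\mathbb B(\ell^2G_i).\]
This is the algebra of matrices in $\A$ that are invariant under all $G_j$ with $j\neq i$, and $\tM=\A_i^{G_i}$.

\begin{lemma}\label{nocentral}
If $\theta$ is irreducible, then the $\Nn$-bimodule $\theta(1)L^2(\A_i)\theta(1)$ has no nonzero central vector.
\end{lemma}

\begin{proof}
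Let $\mathcal R=\theta(\Nn)'\cap\theta(1)\A_i\theta(1)$. The translation unitaries of $G_i$, cut by $\theta(1)$, generate a II$_1$ subfactor of $\mathcal R$. Its relative commutant in $\mathcal R$ is $\theta(\Nn)'\cap\theta(1)\tM\theta(1)=\mathbb C\theta(1)$. So $\mathcal R$ is a factor, and by the bicommutant theorem it is not of type I.

A nonzero central vector would give a nonzero projection $e\in\mathcal R$ of finite trace. For any such $e$, the sum $\sum_{g\in G_i}\alpha_g(e)$ is an element of $L^1(\theta(1)\tM\theta(1))$ of trace $\Tr(e)$ that commutes with $\theta(\Nn)$. It therefore equals $t^{-1}\Tr(e)\theta(1)$. As it dominates $e$, we get $\Tr(e)\geq t$. Then $\mathcal R$ has a minimal projection, a contradiction.
\end{proof}

\section{A completely positive deformation at large scales}\label{sec:pos}

Let $G$ be a finite product of hyperbolic groups. Fix a free ultrafilter $\omega$ on $\mathbb N$, numbers $L_n\geq1$ with $L_n\to\infty$, and semifinite algebras $(\B_n,\Tr_n)$. Put $\M_n=\B_n\vt\Ll(G)$, with trace $\tau_n$.

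Let $\sI$ be the $*$-algebra of sequences $x=(x_n)$, $x_n\in\M_n$, that are bounded in both $\|\cdot\|_\infty$ and $\|\cdot\|_1$. Put $\tau(x)=\lim_\omega\tau_n(x_n)$, and call $x$ positive if every $x_n$ is positive. Let $\cH^\omega$ be the Hilbert space ultraproduct of the $L^2(\M_n)$, and let $\cH$ be the closure of the image of $\sI$ in it. For a bounded function $f$, the sequence $f(D_{L_n})$ defines an operator $f(D)$ on $\cH^\omega$ of norm at most $\sup|f|$. For $f$ as in Lemma \ref{cb}, it maps $\sI$ into $\sI$. We write $\varphi_s=e^{-sD}$.

\begin{theorem}\label{pos}
For all $s>0$ and all positive $x,y\in\sI$ we have $\tau(\varphi_s(x)y)\geq0$.
\end{theorem}

Since $\B_n$ is arbitrary, this holds at every matrix level. Taking $\B_n=\mathbb M_k(\mathbb C)$ and $L_n=1/t_n$ for large $n$ gives Theorem \ref{F}.

It is enough to treat a single hyperbolic group. Indeed, $\varphi_s$ is the composition of the corresponding $L^2$-contractions for the direct factors, the other factors being absorbed in $\B_n$. Taking for $y$ the negative part of $\varphi_s(x)$, the theorem says that each of these maps preserves positivity up to an element of $\|\cdot\|_2$-norm zero. \emph{For the rest of this section, $G$ is hyperbolic.}

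Let $\sI_0\subset\sI$ be the $*$-subalgebra of sequences such that $x_n$ is supported in a ball of radius $O(L_n)$. By Lemma \ref{cb}, the multiplier $D$ with symbols $|g|/L_n$ maps $\sI_0$ into itself. We put $D(1)=0$. The heart of the matter is the following infinitesimal statement.

\begin{proposition}\label{gamma}
For $b\in\sI_0$ and $x\in\sI_0+\mathbb C1$ put
\[\Gamma(x,b)=\tfrac12\,\tau\big(D(b)^*xb+b^*xD(b)-b^*D(x)b\big).\]
Then $\Gamma(y^*y,b)\geq0$ for all $y\in\sI_0+\mathbb C1$ and $b\in\sI_0$.
\end{proposition}

\subsection{Even operators}
Call a kernel $\kappa$ on $G\times G$ \emph{off-diagonal} if it is simple and $(p|q)$ is bounded on its support. Let $\cC$ be the unital $*$-algebra of sequences in $\prod_n\B_n\vt\mathbb B(\ell^2G)$ generated by $\sI_0$ and by the simple functions on $G$, viewed as constant diagonal matrices.

If $\kappa$ and $\Psi$ are simple functions on $G^2$ and $G^3$, and $(e_i)$ are the indicator functions of a partition adapted to them, we write
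\[\kappa\circ X=\sum_{i,j}\kappa_{ij}\,e_iXe_j,\qquad\Psi\circ(X,Y)=\sum_{i,j,l}\Psi_{ijl}\,e_iXe_jYe_l.\]
These expressions do not depend on the partition, and they make sense in any algebra or bimodule over the simple functions. By \eqref{hyp},
\begin{equation}\label{prod}
\chi_k\circ(XY)=\chi_k\circ\big[X(\chi_{k+\delta}\circ Y)+(\chi_{k+\delta}\circ X)(Y-\chi_{k+\delta}\circ Y)\big].
\end{equation}

Let $\cJ$ be the two-sided ideal of $\cC$ generated by all $\kappa\circ x$ with $\kappa$ off-diagonal and $x\in\sI_0$. It is self-adjoint and $G$-invariant. By Subsection \ref{sec:int},
\[\Tr|\kappa\circ x_n|^2\leq C_\kappa\sum_g(1+|g|)\|(x_n)_g\|_2^2=O(L_n).\]
So we can define $\cK$ as the Hilbert space obtained from $\cJ$ by separation and completion for
\[\langle X,Y\rangle=\lim_\omega L_n^{-1}\Tr(Y_n^*X_n).\]
The algebra $\cC$ acts on $\cK$ on both sides, and $G$ acts unitarily through $\alpha$. \emph{Finitely supported functions act as zero on both sides.} Indeed, an element $X\in\cJ$ is a sum of words, each containing a letter from $\sI_0$. Hence $\Tr|fX_n|^2$ and $\Tr|X_nf|^2$ are bounded when $f$ is finitely supported.

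Let $\Q$ be the von Neumann algebra generated by the left action of $\cC$. It is normalized by $G$. We keep the same letter for an element of $\cC$ and its image in $\Q$. Call $X\in\Q$ \emph{even} if it is $G$-invariant and $\chi_k\circ X=0$ for all $k$. By \eqref{prod}, the even elements form a von Neumann algebra $\Q_0$. It contains $1$, because $\chi_k\circ1$ is a finitely supported function.

Let $R\geq\delta$ be an integer. Let $v_R:\mathbb R\to[0,1]$ be equal to $0$ on $(-\infty,R]$, equal to $1$ on $[2R,\infty)$, and affine in between. For a half-integer $j$ and $X\in\Q$ put
\[E_{R,j}(X)=v_R((p|q)-j)\circ X,\qquad E_R=E_{R,0}.\]
By Lemma \ref{types}, each kernel $\one_{(p|q)\geq k}$ acts on $\Q$ with norm at most $C_0$. So an eventually constant function of $(p|q)$ that vanishes at $0$ acts with norm at most $C_0$ times its total variation. Therefore
\begin{equation}\label{ER}
\|E_R\|\leq C_0,\qquad\|E_{R,j}-E_R\|\leq2C_0|j|/R\quad\text{for }|j|\leq R.
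\end{equation}
For $X\in\Q^G$, let $E(X)$ be the ultraweak limit of $E_R(X)$ as $R\to\omega$.

\begin{lemma}
The map $E$ is a $*$-preserving linear projection of $\Q^G$ onto $\Q_0$.
\end{lemma}

\begin{proof}
Each $E_R$ preserves adjoints and fixes $\Q_0$, and $\chi_k\circ E_R(X)=0$ for $R\geq k$. It remains to check that $E(X)$ is invariant. Given $g\in G$, partition $G$ according to the value of $|p|-d(g,p)$. On each product of two parts, $(p|q)_g=(p|q)-j$ for a constant $j$ with $|j|\leq|g|$. So $\|\alpha_g(E_R(X))-E_R(X)\|\to0$ by \eqref{ER}.
\end{proof}

We call $O(X)=X-E(X)$ the \emph{odd part} of $X$, and put $O_R=\mathrm{id}-E_R$. Note that $E$ has no evident positivity property.

For a vector $\xi\in\cK$ we abbreviate $\kappa\circ\xi$ to $\kappa\xi$. The $\chi_k$ are then increasing orthogonal projections on $\cK$. Let $\cK_{\rm loc}$ be the projective limit of the spaces $\chi_k\cK$. The group $G$ acts on $\cK_{\rm loc}$, off-diagonal kernels map $\cK_{\rm loc}$ to $\bigcup_k\chi_k\cK$, and this union pairs with $\cK_{\rm loc}$. For $X\in\Q_0$, identity \eqref{prod} with a vector in place of $Y$, and its adjoint, give
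\begin{equation}\label{prop}
\chi_kX=\chi_kX\chi_{k+\delta},\qquad X\chi_k=\chi_{k+\delta}X\chi_k
\end{equation}
as operators on $\cK$. So $\Q_0$ acts on $\cK_{\rm loc}$ and preserves the space $\cK_{\rm loc}^G$ of invariant elements. On that space consider the positive semidefinite form
\[\cE(\xi,\eta)=\langle w\xi,\eta\rangle.\]
Every $b\in\sI_0$ defines an element $\hat b=(\chi_k\circ b)_k$ of $\cK^G_{\rm loc}$.

\begin{lemma}\label{adjoint}
For $X\in\Q_0$ and $\xi,\eta\in\cK_{\rm loc}^G$ we have $\cE(X\xi,\eta)=\cE(\xi,X^*\eta)$. In particular, $\cE(X\xi,\xi)\geq0$ if $X\geq0$.
\end{lemma}

\begin{proof}
Let $c_a(p,r)=\one_{d(a,r)=|r|}$. This kernel depends only on $r$, so it commutes with $X$ on $\cK$. If $(p|r)\leq\delta$ and $|p|\geq2\delta$, then $d(p,r)\geq|r|$, and $\sum_ac_aw_a(p,r)=1$ by \eqref{level}. By (c), only $a$ in a fixed ball $B$ around $1$ contribute. Finitely many values of $p$ do not matter, so $\sum_{a\in B}c_aw_a\chi_\delta=\chi_\delta$ on $\cK$.

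Translation by $a^{-1}$ sends $w,w_a,c_a$ to $w_{a^{-1}},w,c_{a^{-1}}$, and it fixes $X,\xi,\eta$. With \eqref{prop} we get
\[\langle wX\xi,\eta\rangle=\sum_{a\in B}\langle wXc_aw_a\xi,\eta\rangle=\sum_{a\in B}\langle c_{a^{-1}}w_{a^{-1}}Xw\xi,\eta\rangle=\langle Xw\xi,\eta\rangle.\]
For the last assertion, apply this to $X^{1/2}$.
\end{proof}

\begin{lemma}\label{formula}
For $b\in\sI_0$ and $x\in\sI_0+\mathbb C1$ we have $\Gamma(x,b)=\cE(E(x)\hat b,\hat b)$.
\end{lemma}

\begin{proof}
Put $A_n(p,q,r)=\Tr_n\big(b_n(p,r)^*x_n(p,q)b_n(q,r)\big)$. This is a $G$-invariant function, and all the sums below are finite. By definition,
\[\Gamma(x,b)=\lim_\omega L_n^{-1}\sum_{p,q}(p|q)\,A_n(p,q,1).\]
Fix $R$ and let $V(t)=\sum_{j\geq0}v_R(t-j)$, summed over integers $j$. The function $V$ is affine between consecutive integers, and $V(t+1)-V(t)=1$ for large $t$. So $t-V(t)$ is eventually constant, and $(p|q)-V((p|q))$ is a bounded Schur multiplier. Its contribution to the last sum is $O(\|x_n\|_\infty\|b_n\|_2^2)=O(1)$. We may therefore replace $(p|q)$ by $V((p|q))$.

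For $a\in I(p,1)$ one has $(p|q)-|a|=(p|q)_a-(q|1)_a$. Since $(p|q)\leq|p|$, identity \eqref{level} gives
\[V((p|q))=\sum_aw_a(p,1)\,v_R\big((p|q)_a-(q|1)_a\big).\]
Translating by $a^{-1}$ and writing $r=a^{-1}$, we obtain
\[\Gamma(x,b)=\lim_\omega L_n^{-1}\sum_{p,q,r}w(p,r)\,v_R\big((p|q)-(q|r)\big)A_n(p,q,r).\]
In a nonzero term, $(p|r)=0$ and $(p|q)>\delta$, so $(q|r)\leq\delta$. Splitting according to $j=(q|r)$ and using \eqref{ER},
\[\Gamma(x,b)=\sum_{j\leq\delta}\big\langle E_{R,j}(x)\,\one_{(q|r)=j}\hat b,\,w\hat b\big\rangle=\langle E_R(x)\chi_\delta\hat b,w\hat b\rangle+O(1/R).\]
Let $R\to\omega$ and use \eqref{prop}.
\end{proof}

\subsection{Products of odd operators}
Let $z$ be the unit of the ultraweak closure of $\cJ$ in $\Q$. It is a $G$-invariant central projection, so $z\in\Q_0$ and $E(zX)=zE(X)$. The space $z\cK$ is the closed span of the products $XY$ with $X,Y\in\cJ$, and so it is stable under the involution. Since $\langle XY,Z\rangle=\langle X,ZY^*\rangle$, an element of $\cJ$ acts as zero exactly when, as a vector, it is orthogonal to $z\cK$.

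Thus the image of $\cJ$ in $z\cK$ is a Hilbert algebra, with left von Neumann algebra $z\Q$. This gives $z\Q$ a $G$-invariant normal semifinite faithful trace for which $L^2(z\Q)=z\cK$ and all elements of $\cJ$ are square integrable \cite[Part I, Chapters 5 and 6]{Dix81}. Put
\[\cD=\{X\in z\Q^G:\ \chi_k\circ X\in L^2(z\Q)\text{ for all }k\}.\]
By \eqref{prod}, $\cD$ is a $*$-algebra. It contains $z\Q_0$ and $z\sI_0$, and hence is stable under $E$ and $O$. Each $X\in\cD$ defines $\hat X=(\chi_k\circ X)_k\in\cK^G_{\rm loc}$, which vanishes exactly when $X$ is even. If $X\in z\Q_0$ and $Y\in\cD$, then $\widehat{XY}=X\hat Y$ by \eqref{prod}.

\begin{theorem}\label{odd}
For all $X,Y\in\cD$, the product $O(X)O(Y)$ is even.
\end{theorem}

\begin{proof}
Put $Z=O(X)O(Y)\in\cD$. Let $\Psi$ be a simple function on $G^3$ such that $(p|q)$, $(q|r)$ and $(p|r)$ are bounded on its support. Then $\Psi\circ(X,Y)$ lies in $\chi_kL^2(z\Q)$ for some $k$, and we can define
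\[\mu(\Psi)=\langle\Psi\circ(X,Y),\hat Z\rangle.\]
The linear functional $\mu$ is invariant under translations. It is not affected by the values of $\Psi$ on $\{p=1\}$ or on $\{r=1\}$.

Let $\psi:\mathbb R\to\mathbb R$ be continuous, compactly supported and affine between consecutive integers. Put
\[\Psi_\psi(p,q,r)=w(p,r)\,\psi\big((p|q)-(q|r)\big).\]
If $w(p,r)\neq0$, then $\min\{(p|q),(q|r)\}\leq\delta$. So $\mu(\Psi_\psi)$ is defined.

\begin{claim}\label{haar}
There is $c\in\mathbb C$ such that $\mu(\Psi_\psi)=c\int\psi$ for all such $\psi$.
\end{claim}

\noindent\emph{Proof of Claim \ref{haar}.} Every $\psi$ is a finite linear combination of integer translates of one tent function. So it suffices to show that $\mu(\Psi_\psi)=\mu(\Psi_{\psi(\cdot+1)})$.

If $1,a\in I(p,r)$ and $d(a,r)=|r|+1$, then $(p|q)-(q|r)=(p|q)_a-(q|r)_a+1$. Hence \eqref{level} gives, for $p\neq1$,
\[\Psi_\psi(p,q,r)=\sum_aw(p,r)\,w_a(p,r)\,\one_{d(a,r)=|r|+1}\,\psi\big((p|q)_a-(q|r)_a+1\big).\]
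By (c), the sum can be taken over a fixed ball around $1$. Translating the term with index $a$ by $a^{-1}$ does not change its $\mu$-value. The translated terms add up to
\[\sum_aw_{a^{-1}}(p,r)\,w(p,r)\,\one_{d(a^{-1},r)=|r|-1}\,\psi\big((p|q)-(q|r)+1\big).\]
For $r\neq1$ this is $\Psi_{\psi(\cdot+1)}(p,q,r)$, by \eqref{level} again.\hfill$\blacksquare$

\vskip 0.06in
For integers $R,S\geq\delta$, take $\psi(t)=1-v_R(t)-v_S(-t)$, so that $\int\psi=\frac32(R+S)$. Write $i=(p|q)$ and $j=(q|r)$. On the support of $w(p,r)$ we have $v_R(i)v_S(j)=0$. Therefore
\[w\circ\big(O_R(X)O_S(Y)\big)=\Psi'\circ(X,Y),\qquad\Psi'=w(p,r)\big(1-v_R(i)-v_S(j)\big),\]
and
\[\Psi_\psi-\Psi'=w(p,r)\big[(v_R(i)-v_R(i-j))\one_{j\leq\delta}+(v_S(j)-v_S(j-i))\one_{i\leq\delta}\big].\]
Applied to $(X,Y)$, the first summand gives
\[w\circ\sum_{j\leq\delta}(E_R-E_{R,j})(X)\,\big(\one_{(q|r)=j}\circ Y\big),\]
whose $L^2$-norm is $O(1/R)$ by \eqref{ER}. In the same way the second gives $O(1/S)$. So
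\begin{equation}\label{linear}
\big\langle w\circ(O_R(X)O_S(Y)),\hat Z\big\rangle=\tfrac32c\,(R+S)+O(1/R+1/S).
\end{equation}

The operators $O_R(X)$ and $O_S(Y)$ are uniformly bounded, and $\chi_\delta\circ O_R(X)=\chi_\delta\circ X$, $\chi_\delta\circ O_S(Y)=\chi_\delta\circ Y$. By \eqref{prod} with $k=0$, the elements $w\circ(O_R(X)O_S(Y))$ are bounded in $L^2(z\Q)$, uniformly in $R$ and $S$. Hence \eqref{linear} forces $c=0$.

Now let $S\to\omega$ and then $R\to\omega$. These elements converge to $w\circ Z$ ultraweakly, and so also weakly in $L^2(z\Q)$. From \eqref{linear} we get $\langle w\hat Z,\hat Z\rangle=0$, that is, $w\circ Z=0$. By invariance, $w_a\circ Z=0$ for all $a$. By (b), the support of $\chi_k$ is covered by the supports of finitely many $w_a$. Thus $\chi_k\circ Z=0$ for all $k$.
\end{proof}

\subsection{Positivity}
\begin{proof}[Proof of Proposition \ref{gamma}]
Write $zy=Y_0+Y_1$ with $Y_0=E(zy)$ and $Y_1=O(zy)$. The element $(1-z)y^*y$ is even, since $(1-z)\cJ=0$ in $\Q$. The element $Y_1^*Y_1$ is even by Theorem \ref{odd}. Therefore
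\[E(y^*y)=X+Y_2+Y_2^*,\qquad X=(1-z)y^*y+Y_0^*Y_0+Y_1^*Y_1,\qquad Y_2=E(Y_0^*Y_1),\]
and $X$ is a positive element of $\Q_0$. Put $b_1=O(zb)$, so that $\hat b_1=z\hat b$. By Theorem \ref{odd},
\[Y_2b_1=Y_0^*(Y_1b_1)-O(Y_0^*Y_1)\,b_1\]
is even. Hence $Y_2\hat b=Y_2\hat b_1=\widehat{Y_2b_1}=0$. By Lemmas \ref{formula} and \ref{adjoint},
\[\Gamma(y^*y,b)=\cE(X\hat b,\hat b)+2\operatorname{Re}\cE(Y_2\hat b,\hat b)=\cE(X\hat b,\hat b)\geq0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
Let $u\in1+\sI_0$ be self-adjoint and let $k\geq1$. Apply Proposition \ref{gamma} with $b=u-1$ and $y=u^{k-1}$. As $D$ is symmetric and $\tau\circ D=0$, this reads
\[2\,\tau\big(u^{2k-1}D(u)\big)\geq\tau\big((u^2)^{k-1}D(u^2)\big).\]
By induction, $\tau(u^{k-1}D(u))\geq0$ for all such $u$ whenever $k$ is a power of $2$.

Suppose first that $x\in\sI_0$ and $0\leq x\leq1$. Put $u_s=1-\varphi_s(x)$. By Lemma \ref{cb}, $D$ is bounded for $\|\cdot\|_\infty+\|\cdot\|_1$, uniformly in $n$, on the elements supported in a ball of radius $CL_n$. So we may differentiate under the ultralimit. For $k\geq2$ a power of $2$,
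\[\frac d{ds}\tau(u_s^k-1)=-k\,\tau\big(u_s^{k-1}D(u_s)\big)\leq0,\quad\text{so}\quad\tau(u_s^k-1)\leq\tau(u_0^k-1)\leq0.\]
Let $\eta>0$ and let $e$ be the sequence of spectral projections of $\varphi_s(x)$ for $(-\infty,-\eta)$. For real $\lambda$ we have
\[(1-\lambda)^k-1\geq\big((1+\eta)^k-1\big)\one_{\lambda<-\eta}-k|\lambda|.\]
Hence $((1+\eta)^k-1)\tau(e)\leq k\,\tau(|\varphi_s(x)|)$. Letting $k\to\infty$ gives $\tau(e)=0$. So $\tau(\varphi_s(x)y)\geq-\eta\,\tau(y)$ for every positive $y\in\sI$, and $\eta$ was arbitrary.

For the general case, let $P_0$ be the projection of $\cH$ onto the closure $\cH_0$ of $\sI_0$. Approximating $e^{-st}$ uniformly by functions in $C_c^\infty[0,\infty)$ shows that $\varphi_s(\cH)\subseteq\cH_0$. By self-adjointness, $\varphi_s=\varphi_sP_0$ on $\cH$.

The image of $\sI_0$ in $\cH_0$ is a Hilbert algebra. Indeed, products are dense in it: for self-adjoint $a\in\sI_0$ and polynomials $h$ with $h(0)=0$, the quantity $\|a-ah(a)\|_2^2\leq\tau(|a|)\sup_{|\lambda|\leq\|a\|_\infty}|\lambda||1-h(\lambda)|^2$ can be made arbitrarily small. So the closure of $\{b^*b:b\in\sI_0\}$ is a self-dual cone in $\cH_0$. If $x\in\sI$ is positive, then $\langle P_0x,b^*b\rangle=\tau(bxb^*)\geq0$ for all $b\in\sI_0$, and hence $P_0x$ lies in this cone. The first case now gives $\tau(\varphi_s(x)y)=\langle\varphi_sP_0x,y\rangle\geq0$.
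\end{proof}

\section{Finiteness of embeddings}\label{sec:fin}

In this section $G=G_1\times\dots\times G_m$ is a product of icc hyperbolic groups and $\Nn$ is a II$_1$ factor with property (T). We keep the notation $F,\Lambda,\nu^k,\rho,\tM,\A_i$ of Subsection \ref{sec:T}.

\subsection{A uniform bound on word length}
\begin{theorem}\label{short}
Let $0<\varepsilon<1-\rho$. There is an integer $L\geq1$ such that every irreducible embedding of $\Nn$ into any $\Ll(G)^t$, $t>0$, has a conjugate $\theta$ satisfying
\begin{equation}\label{energy}
\sum_{g\in G}e^{-|g|/L}\|\theta(u)_g\|_2^2\geq(1-\varepsilon)\,\tau(\theta(1))\qquad\text{for all }u\in F.
\end{equation}
\end{theorem}

\begin{proof}
Each embedding satisfies \eqref{energy} for all large $L$. Suppose the theorem fails. Then there are irreducible embeddings $\theta_n$ and integers $L_n\to\infty$ such that $\theta_n$ satisfies \eqref{energy} with $L=L_n$, while no conjugate of $\theta_n$ satisfies it with a smaller positive integer.

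We use the setting of Section \ref{sec:pos} with $\B_n=\mathbb B(\ell^2\mathbb N)$, the trace being rescaled so that $\tau_n(\theta_n(1))=1$. Identify $x\in\Nn$ with $(\theta_n(x))\in\sI$. Write $1_\Nn=(\theta_n(1))$ and $\sI_\Nn=1_\Nn\sI$.

By Theorem \ref{pos} at all matrix levels, the formula
\[\langle a\otimes b,a'\otimes b'\rangle=\tau\big(\varphi_s(a'^*a)\,bb'^*\big)\]
defines a positive semidefinite form on the algebraic tensor product $\sI_\Nn\otimes\sI_\Nn^*$. Its separated completion $\cH_s$ is a Hilbert $\Nn$-bimodule for $x(a\otimes b)y=xa\otimes by$. The actions are normal because their coefficients on elementary tensors are $\|\cdot\|_2$-continuous. For $b,c,c'\in\sI_\Nn$ and $v\in\Lambda$,
\[\langle\varphi_s(b^*vc),b^*vc'\rangle=\langle v(c\otimes c'^*)v^*,\,b\otimes b^*\rangle_{\cH_s}.\]
The exponentials span a dense subspace of $C_0[0,\infty)$. So \eqref{gap} shows that, for $f\in C_0[0,\infty)$ and $g\in\Lambda$, the limit
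\begin{equation}\label{mean}
\lim_{k\to\infty}\int\big\langle f(D)(b^*vgc),\,b^*vgc'\big\rangle\,d\nu^k(v)
\end{equation}
exists and does not depend on $g$. For $c'=c$ it equals $\int f\,d\mu_{b,c}$, where $\mu_{b,c}$ is a positive measure on $[0,\infty)$ of mass at most $\|b\|_\infty^2\|c\|_2^2$. Let $r$ be the infimum of the union of the supports of all the $\mu_{b,c}$.

The vector $\Omega=1_\Nn\otimes1_\Nn\in\cH_1$ has norm at most $1$. By \eqref{energy}, $\langle u\Omega u^*,\Omega\rangle\geq1-\varepsilon>\rho$ for all $u\in F$. So $P_c\Omega\neq0$ by \eqref{gap}. This means that $\mu_{1_\Nn,1_\Nn}\neq0$, and hence $r<\infty$.

\begin{claim}\label{normal}
For $s\geq1$ there are operators $W^\pm$ on $\cH$ with $\|W^\pm\|^2\leq Cs^m$ such that
\[\langle\varphi_s(x)y,y'\rangle=\langle x\,\varphi_{s-1}W^+y,\ \varphi_{s-1}W^-y'\rangle\qquad\text{for all }x,y,y'\in\sI.\]
\end{claim}

\noindent\emph{Proof of Claim \ref{normal}.} Lemma \ref{cut} gives such operators $V^\pm$ on $\cH^\omega$. The projection $P$ of $\cH^\omega$ onto $\cH$ commutes with $\varphi_{s-1}$ and with left multiplication by $\sI$. We take $W^\pm=PV^\pm$. Put $\zeta=x\,\varphi_{s-1}V^+y$ and $\eta=\varphi_{s-1}V^-y'$. We have to show that $\langle\zeta,(1-P)\eta\rangle=0$.

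The sequence $(\zeta_n)$ is bounded in $L^2$, and also in $L^1$ since $(x_n)$ is bounded in $L^2$. For $\lambda>0$ let $e_n$ be the spectral projection of $|\zeta_n^*|$ for $(\lambda,\infty)$. Then $e=(e_n)\in\sI$, $\tau(e)=O(\lambda^{-2})$ and $(1-e)\zeta\in\sI$. Therefore
\[\langle\zeta,(1-P)\eta\rangle=\langle e\zeta,\eta\rangle-\langle\zeta,eP\eta\rangle=\langle\varphi_s(ex)y,y'\rangle-\langle\zeta,eP\eta\rangle.\]
As $\lambda\to\infty$, the projections $e$ tend strongly to $0$ on $\cH$. So both terms tend to $0$.\hfill$\blacksquare$

\begin{claim}\label{zero}
We have $r=0$.
\end{claim}

\noindent\emph{Proof of Claim \ref{zero}.} Fix $b,c\in\sI_\Nn$ and $s>1$. For $v_1,v_2\in\Lambda$ apply Claim \ref{normal} to $x=b^*v_1^*v_2c$, $y=c^*v_2^*$ and $y'=b^*v_1^*$. This gives $\langle\varphi_s(x),x\rangle=\langle\eta^+(v_2),\eta^-(v_1)\rangle$, where
\[\eta^+(v)=vc\,\varphi_{s-1}W^+(c^*v^*),\qquad\eta^-(v)=vb\,\varphi_{s-1}W^-(b^*v^*).\]
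Let $\eta^\pm\in1_\Nn\cH$ be weak cluster points of the bounded sequences $\int\eta^\pm(v)\,d\nu^k(v)$. If $v_1,v_2$ are independent with laws $\nu^k,\nu^l$, then $v_1^*v_2$ has law $\nu^{k+l}$. Hence
\[\int e^{-st}\,d\mu_{b,c}(t)=\langle\eta^+,\eta^-\rangle.\]
For $\zeta\in\sI_\Nn$ we have $\langle\eta^+(v),\zeta\rangle=\langle W^+(c^*v^*),\varphi_{s-1}(c^*v^*\zeta)\rangle$. By the Cauchy--Schwarz inequality and the definition of $r$,
\[|\langle\eta^+,\zeta\rangle|^2\leq Cs^m\|c\|_2^2\int e^{-2(s-1)t}\,d\mu_{c,\zeta}(t)\leq Cs^m\|c\|_2^2\|c\|_\infty^2\,e^{-2(s-1)r}\|\zeta\|_2^2.\]
As $\sI_\Nn$ is dense in $1_\Nn\cH$, this bounds $\|\eta^+\|^2$. The same argument applies to $\eta^-$. Thus
\[\int e^{-st}\,d\mu_{b,c}(t)=O(s^me^{-2sr})\qquad\text{as }s\to\infty,\]
and $\mu_{b,c}$ is supported on $[2r,\infty)$. Since $b,c$ were arbitrary, $r\geq2r$. As $r$ is finite, $r=0$.\hfill$\blacksquare$

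\vskip 0.06in
Choose $\gamma>0$ with $e^{-10m\gamma}>1-\varepsilon$, and put $R_n=\lceil\gamma L_n\rceil$. Call a vector of $\cH^\omega$ \emph{short} if it is represented by a sequence whose $n$-th term is supported on $\{h\in G:|h_i|\leq5R_n\text{ for all }i\}$.

\begin{claim}\label{corner}
There is $a\in\sI_\Nn$ with $\|a\|_2\neq0$ such that $a^*ga$ is short for every $g\in\Lambda$.
\end{claim}

\noindent\emph{Proof of Claim \ref{corner}.} Let $f\in C_c^\infty[0,\infty)$ be positive on $[0,\gamma)$ and zero elsewhere. By Claim \ref{zero} there are $b,c\in\sI_\Nn$ with $\int f\,d\mu_{b,c}>0$. For $v\in\Lambda$ put $y(v)=f(D)(b^*vc)$. These elements are uniformly bounded in $\|\cdot\|_\infty$ and $\|\cdot\|_1$, and $y(v)_n$ is supported in the ball of radius $R_n$. By \eqref{mean}, the averages $\int v^*b\,y(v)\,d\nu^k(v)$ converge weakly to some $a\in1_\Nn\cH$, and more generally
\begin{equation}\label{ga}
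ga=\lim_{k\to\infty}\int v^*b\,y(vg)\,d\nu^k(v)\qquad\text{weakly, for every }g\in\Lambda.
\end{equation}
We have $\langle a,c\rangle=\int f\,d\mu_{b,c}>0$. By the usual diagonal argument, the sequences in $\sI_\Nn$ with prescribed bounds on $\|\cdot\|_\infty$ and $\|\cdot\|_1$ have closed convex image in $\cH$. So $a$ is represented by an element of $\sI_\Nn$.

Fix $g\in\Lambda$, an index $i$, and $\xi=(\xi_n)\in\cH^\omega$ with $\xi_n$ supported on $\{|h_i|>5R_n\}$. We must show that $\langle a^*ga,\xi\rangle=0$. Apply \eqref{ga} first to $a$, and then to $v_1ga$ for each $v_1$. This gives
\begin{equation}\label{double}
\langle a^*ga,\xi\rangle=\lim_k\lim_l\int\!\!\int\big\langle y(v_1)^*\,(b^*v^*b)\,y(vv_1g),\ \xi\big\rangle\,d\nu^k(v_1)\,d\nu^l(v).
\end{equation}
We bound the inner integral by $C\rho^{k/2}$, with $C$ independent of $k$ and $v$.

Fix $k$, $v$ and a large $n$, and drop the index $n$. Enumerate the support of $\nu^k$ as $(g_j)_j$ and put $\lambda_j=\nu^k(g_j)^{1/2}$. By Lemma \ref{nocentral} and \eqref{gap}, the family $(\lambda_j\theta(g_j))_j$ in $\A_i$ satisfies the hypothesis of Lemma \ref{rowcol} with $\kappa^2=\rho^k$. The map $X\mapsto f(d(p,q)/L)\circ(b^*Xc)$ preserves $\A_i$, and by Lemma \ref{cb} it is completely bounded uniformly in $n$. Apply it to the decomposition from Lemma \ref{rowcol} and take adjoints. We obtain $x_j',x_j''\in\A_i$ with
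\[\lambda_jy(g_j)^*=x_j'+x_j'',\qquad\Big\|\sum_jx_j'x_j'^*\Big\|\leq C\rho^k,\qquad\Big\|\sum_jx_j''^*x_j''\Big\|\leq C\rho^k.\]
Put $z_j=\lambda_jy(vg_jg)$, so that $\sum_j\|z_j\|_\infty^2\leq C$. For every $Y\in L^2(\A_i)$,
\begin{align*}
\Big\|\sum_jx_j'Yz_j\Big\|_2^2&\leq\Big\|\sum_jx_j'x_j'^*\Big\|\sum_j\|Yz_j\|_2^2\leq C^2\rho^k\|Y\|_2^2,\\
\Big\|\sum_jx_j''Yz_j\Big\|_2^2&\leq\sum_j\|x_j''Y\|_2^2\sum_j\|z_j\|_\infty^2\leq C^2\rho^k\|Y\|_2^2.
\end{align*}
Now apply Lemma \ref{AO} to the group $G_i$ and the vectors $b^*v^*b$ and $\xi$, absorbing the other direct factors in $\B$. The inner integral in \eqref{double} becomes $\langle\sum_j(x_j'+x_j'')Yz_j,\Xi\rangle$, where $\|Y\|_2\|\Xi\|_2$ is bounded independently of $k,v,n$. This proves the bound, so \eqref{double} vanishes.\hfill$\blacksquare$

\vskip 0.06in
We can now improve the embeddings $\theta_n$. Normalize $a$ so that $\|a_n\|_2=1$ for $\omega$-almost all $n$. Choose isometries $S_v\in\mathbb B(\ell^2\mathbb N)$, $v\in\Lambda$, with orthogonal ranges. For fixed $k$ put
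\[A=\sum_v\nu^k(v)^{1/2}\,vaS_v^*\in\sI_\Nn.\]
Then $A^*uA$ is short for every $u\in F$. Also $AA^*=\int vaa^*v^*\,d\nu^k(v)$, so $\|A\|_\infty\leq\|a\|_\infty$. Since $\theta_n$ is irreducible, \eqref{gap} gives
\[\big\||A_n^*|-\theta_n(1)\big\|_2\leq\|A_nA_n^*-\theta_n(1)\|_2\leq\rho^k\|a\|_\infty.\]
As $\tM$ is a II$_\infty$ factor, we can write $A_n=|A_n^*|U_n$ with $U_n$ a partial isometry and $U_nU_n^*=\theta_n(1)$. Then $\|A_n-U_n\|_2\leq\rho^k\|a\|_\infty$. The conjugates $\theta_n'=U_n^*\theta_n(\cdot)U_n$ therefore satisfy
\[\|\theta_n'(u)-A_n^*\theta_n(u)A_n\|_2\leq C\rho^k\qquad(u\in F),\]
with $C$ independent of $k$. Put $L_n'=\lceil L_n/2\rceil$. Since $5mR_n/L_n'\to10m\gamma$, we get
\[\lim_\omega\sum_ge^{-|g|/L_n'}\|\theta_n'(u)_g\|_2^2\geq e^{-10m\gamma}(1-C^2\rho^{2k})\qquad(u\in F).\]
For large $k$ the right side exceeds $1-\varepsilon$. Then for $\omega$-almost all $n$ the embedding $\theta_n'$ satisfies \eqref{energy} with $L_n'<L_n$. This contradicts the choice of $L_n$.
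\end{proof}

\subsection{Compactness}
It remains to combine Theorem \ref{short} with Connes' local rigidity argument \cite{Con80}. We return to the usual trace on $\mathbb B(\ell^2\mathbb N)$.

\begin{proof}[Proof of Theorem \ref{B}]
Choose $\varepsilon>0$ with $4\sqrt\varepsilon<(1-\rho)(1-5\sqrt\varepsilon)$. Let $L$ be given by Theorem \ref{short}, and let $B$ be the ball of radius $L$ in $G$. Suppose that $\theta$ satisfies \eqref{energy} and $t=\tau(\theta(1))\leq T$. For $u\in F$ and $g\in G$ we have
\[\sum_{h\notin B}\|\theta(u)_h\|_2^2\leq2\varepsilon t,\qquad\|\theta(u)_g\|_2\leq\|\theta(u)_g\|_1\leq\|\theta(u)\|_1=t.\]
Hence $(1-2\varepsilon)t\leq|B|t^2$, so
\begin{equation}\label{t0}
t\geq t_0:=(1-2\varepsilon)/|B|.
\end{equation}
An operator of trace norm at most $t$ is within $t/\sqrt k$, in Hilbert--Schmidt norm, of an operator of rank at most $k$. Take $k\geq|B|T/\varepsilon$ and $l=2k|F||B|$. After conjugating $\theta$ by a unitary of $\mathbb B(\ell^2\mathbb N)$, each $\theta(u)$ with $u\in F$ is then within $\sqrt{3\varepsilon t}$ of the fixed finite dimensional space $\mathbb M_l(\mathbb C)\otimes\operatorname{span}\{u_g:g\in B\}$.

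Suppose there are infinitely many pairwise non-conjugate irreducible embeddings $\theta_n$ with $t_n\leq T$, and put each in this form. After passing to a subsequence, $t_n\to t\geq t_0$, and the projections of the $\theta_n(u)$ to the finite dimensional space converge. So we can find two of them, $\theta$ and $\theta'$, such that
\[\|\theta(u)-\theta'(u)\|_2\leq4\sqrt{\varepsilon t}\quad(u\in F),\qquad\|\theta(1)\|_2\geq(1-\sqrt\varepsilon)\sqrt t.\]
Consider $\xi=\theta(1)\theta'(1)$ in the $\Nn$-bimodule $\theta(1)L^2(\tM)\theta'(1)$. As $1\in F$, we have $\|\xi\|_2\geq(1-5\sqrt\varepsilon)\sqrt t$. For $u\in F$,
\[\|\theta(u)\xi-\xi\theta'(u)\|_2=\|\theta(1)(\theta(u)-\theta'(u))\theta'(1)\|_2\leq4\sqrt{\varepsilon t}<(1-\rho)\|\xi\|_2.\]
By \eqref{gap}, there is a nonzero central vector. Its polar part intertwines $\theta$ and $\theta'$, and by irreducibility its supports are $\theta(1)$ and $\theta'(1)$. So $\theta$ and $\theta'$ are conjugate, a contradiction.
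\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By \cite{Oza03}, the von Neumann algebra of a hyperbolic group is solid: diffuse subalgebras have amenable relative commutant. This passes to corners. It therefore holds for all amplifications of $\Ll(G)$, which are corners of algebras $\Ll(G\times G_0)$ with $G_0$ finite. Since $\Nn$ is a nonamenable factor, $\theta(\Nn)'\cap\Ll(G)^t$ is atomic for every embedding $\theta$.

Thus $\theta$ is a direct sum of irreducible embeddings. If $t\leq T$, there are at most $T/t_0$ summands by \eqref{t0}. By Theorem \ref{B}, there are finitely many possibilities for each of them.
\end{proof}

The proof also shows that $\theta(\Nn)'\cap\Ll(G)^t$ is finite dimensional.

\section{Applications to factor invariants and W$^*$-rigidity}

\subsection{Fundamental groups and endomorphisms}

\begin{proof}[Proof of Corollary \ref{D}]
Replacing the ambient hyperbolic group by its free product with $\mathbb F_2$, we may assume that $\Gamma\leqslant G$ with $G$ icc hyperbolic. Let $H\leqslant\Gamma$ be infinite with property (T). Then $H$ is non-elementary, so only finitely many of its elements have a finite conjugacy class in $H$. Hence $\Ll(H)$ has a minimal central projection $z$. The II$_1$ factor $\Nn=\Ll(H)z$ is generated by a unitary representation of $H$, so it has property (T).

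If $t\in\cF_s(\Ll(\Gamma))$, then $\Nn$ embeds into $\Ll(G)^{\tau(z)t^k}$ for every $k\geq1$. Theorem \ref{A} forces $t\geq1$. The fundamental group is a subgroup contained in $\cF_s(\Ll(\Gamma))$, so it is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Part (1) is a case of Corollary \ref{D}. By the same corollary and Theorem \ref{A} with $\Nn=\M$, the set $\cF_s(\M)$ lies in $[1,\infty)$ and meets every bounded interval in a finite set. A subfactor $\mathcal P\subseteq\M$ of index $t$ gives $\M\subseteq\langle\M,e_{\mathcal P}\rangle\cong\mathcal P^t\subseteq\M^t$. So $\mathcal I(\M)\subseteq\cF_s(\M)$, and (3) follows.

For (2) we adapt the usual group theoretic deduction of the co-Hopf property from finiteness; compare \cite{RS94}. By Theorem \ref{A}, the unitary conjugacy classes of endomorphisms of $\M$ form a finite semigroup. In particular $\Out(\M)$ is finite, and every endomorphism has a power $\theta$ whose class is idempotent. It suffices to show that such a $\theta$ is inner.

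Write $\theta^2=\ad(u)\circ\theta$ and put $\psi=\ad(u^*)\circ\theta$. Then $\psi$ is the identity on $\theta(\M)$. So $\psi$ maps the finite dimensional algebra $\mathcal R=\theta(\M)'\cap\M$ into itself, hence onto itself. The class of $\psi$ is idempotent, so $\psi^2=\ad(v)\circ\psi$ for a unitary $v$. Restricting to $\theta(\M)$ shows that $v\in\mathcal R$. Thus $v=\psi(v')$ for a unitary $v'$, and $\psi(\psi(x))=\psi(v'xv'^*)$ for all $x\in\M$. Since $\psi$ is injective, $\psi=\ad(v')$.
\end{proof}

\subsection{Groups with a given factor}
We use the following theorem of Ioana, Popa and Vaes \cite[Theorem 3.1]{IPV10}. Let $H,H'$ be icc groups with $\Ll(H)=\Ll(H')$, with canonical unitaries $(v_h)_{h\in H}$ and $(u_g)_{g\in H'}$. Put $\mathrm h(x)=\max_{h\in H}|\tau(xv_h^*)|$. If $\inf_{g\in H'}\mathrm h(u_g)>0$, then $H\cong H'$.

\begin{proof}[Proof of Theorem \ref{E}]
Put $\M=\Ll(G)$ and suppose $\M^t=\Ll(H)$ with $t\leq T$. Then $H$ is icc, so the comultiplication
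\[\Delta_H:\M^t\to\M^t\vt\M^t,\qquad\Delta_H(v_h)=v_h\otimes v_h,\]
is irreducible. Amplifying by $1/t$ gives an irreducible embedding $\M\to\Ll(G\times G)^t$. By Theorem \ref{B}, there are finitely many possibilities for $t$, and for each of them finitely many for $\Delta_H$ up to unitary conjugacy.

Suppose then that $\M^t=\Ll(H)=\Ll(H')$ and that $\Delta_H(u_g)=\Omega(u_g\otimes u_g)\Omega^*$ for a unitary $\Omega$ and all $g\in H'$. Choose a contraction $\Omega_0$ in the algebraic tensor product with $\|\Omega-\Omega_0\|_2\leq\frac14$. Then
\[|\langle\Omega_0(u_g\otimes u_g)\Omega_0^*,\Delta_H(u_g)\rangle|\geq\tfrac12.\]
Expanding in the basis $(v_h)$ shows that $|\langle y\otimes y',\Delta_H(x)\rangle|\leq\mathrm h(x)\|y\|_2\|y'\|_2$. So the left side above is at most $C\,\mathrm h(u_g)$, with $C$ depending only on $\Omega_0$. Hence $\inf_g\mathrm h(u_g)>0$, and $H\cong H'$.
\end{proof}

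In \cite[Section 7]{AMACK25} it is asked whether infinitely many commensurable icc hyperbolic groups can have pairwise non-stably isomorphic factors. For uniform lattices in $Sp(n,1)$, $n\geq2$, a positive answer follows from \cite{OAI26c}. The phenomenon turns out to be general.

\begin{corollary}\label{commens}
Let $G$ be an icc hyperbolic group with property (T). Every strictly decreasing sequence $(H_k)$ of finite index subgroups of $G$ has a subsequence whose factors are pairwise non-stably isomorphic.
\end{corollary}

\begin{proof}
Each $H_k$ is icc hyperbolic with property (T), and by Corollary \ref{C}(2) these groups are pairwise non-isomorphic. Fix $k$. If $l>k$ and $\Ll(H_l)\cong\Ll(H_k)^t$, then $\Ll(H_k)^t$ embeds into $\Ll(H_k)$, so $t\leq1$ by Corollary \ref{C}(3). By Theorem \ref{E}, this happens for only finitely many $l$. The subsequence can now be chosen inductively.
\end{proof}

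Two questions remain beyond the present methods.

\begin{problem}
Is $\cF_s(\Ll(G))=\mathbb N$ for every nontrivial torsion-free hyperbolic group $G$ with property (T)?
\end{problem}

Relative biexactness is now known for finitely generated exact relatively hyperbolic groups \cite{CTY26}. Our argument, however, uses the local finiteness of the hyperbolic graph in Lemma \ref{types} and in the compactness step.

\begin{problem}
Is $\cF(\Ll(G))=\{1\}$ for every icc property (T) group $G$ that is hyperbolic relative to a finite family of proper subgroups?
\end{problem}

\begin{thebibliography}{AMACK25}

\bibitem[AMACK25]{AMACK25} J. F. Ariza Mejia, D. N. Amaraweera, I. Chifan, and K. Khan, Relative solidity results and their applications to computations of some II$_1$ factor invariants, arXiv preprint, September 2025.

\bibitem[AO75]{AO75} C. A. Akemann and P. A. Ostrand, On a tensor product C$^*$-algebra associated with the free group on two generators, \emph{J. Math. Soc. Japan} \textbf{27} (1975), 589--599.

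\bibitem[Bes88]{Bes88} M. Bestvina, Degenerations of the hyperbolic space, \emph{Duke Math. J.} \textbf{56} (1988), 143--161.

\bibitem[CDHK20]{CDHK20} I. Chifan, S. Das, C. Houdayer, and K. Khan, Examples of property (T) II$_1$ factors with trivial fundamental group, \emph{Amer. J. Math.} \textbf{146} (2024), 435--465.

\bibitem[CIOS22a]{CIOS22a} I. Chifan, A. Ioana, D. Osin, and B. Sun, Wreath-like products of groups and their von Neumann algebras I: W$^*$-superrigidity, \emph{Ann. of Math.} \textbf{198} (2023), 1261--1303.

\bibitem[CIOS23b]{CIOS23b} I. Chifan, A. Ioana, D. Osin, and B. Sun, Wreath-like products of groups and their von Neumann algebras II: Outer automorphisms, arXiv:2304.07457.

\bibitem[CIOS24]{CIOS24} I. Chifan, A. Ioana, D. Osin, and B. Sun, Wreath-like products of groups and their von Neumann algebras III: Embeddings, arXiv:2402.19461.

\bibitem[CJ85]{CJ85} A. Connes and V. Jones, Property T for von Neumann algebras, \emph{Bull. London Math. Soc.} \textbf{17} (1985), 57--62.

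\bibitem[Con80]{Con80} A. Connes, A factor of type II$_1$ with countable fundamental group, \emph{J. Operator Theory} \textbf{4} (1980), 151--153.

\bibitem[CTY26]{CTY26} I. Chifan, K. Toyosawa, and Z. Yang, Relative biexactness for relative hyperbolic groups and some applications, arXiv:2608.23991.

\bibitem[Dix81]{Dix81} J. Dixmier, \emph{Von Neumann algebras}, North-Holland, Amsterdam, 1981.

\bibitem[dlH95]{dlH95} P. de la Harpe, Operator algebras, free groups and other groups, \emph{Ast\'erisque} \textbf{232} (1995), 121--153.

\bibitem[HKS19]{HKS19} W. Hebisch, M. G. Kuhn, and T. Steger, Free group representations: duplicity on the boundary, arXiv:1905.03011.

\bibitem[IPV10]{IPV10} A. Ioana, S. Popa, and S. Vaes, A class of superrigid group von Neumann algebras, \emph{Ann. of Math.} \textbf{178} (2013), 231--286.

\bibitem[MdlS17]{MdlS17} T. Mei and M. de la Salle, Complete boundedness of heat semigroups on the von Neumann algebra of hyperbolic groups, \emph{Trans. Amer. Math. Soc.} \textbf{369} (2017); arXiv:1405.5178.

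\bibitem[MR17]{MR17} T. Mei and \'E. Ricard, Free Hilbert transforms, \emph{Duke Math. J.} \textbf{166} (2017), 2153--2182.

\bibitem[MvN43]{MvN43} F. J. Murray and J. von Neumann, On rings of operators. IV, \emph{Ann. of Math.} \textbf{44} (1943), 716--808.

\bibitem[OAI26a]{OAI26a} OpenAI, An isomorphism of the free group factors, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[OAI26b]{OAI26b} OpenAI, Arithmeticity of twisted finite correspondences for lattices over local fields, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[OAI26c]{OAI26c} OpenAI, The arithmetic category and stable recovery of lattice factors, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Oza03]{Oza03} N. Ozawa, Solid von Neumann algebras, \emph{Acta Math.} \textbf{192} (2004), 111--117.

\bibitem[Oza07]{Oza07} N. Ozawa, Weak amenability of hyperbolic groups, \emph{Groups Geom. Dyn.} \textbf{2} (2008), 271--280.

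\bibitem[Pau91]{Pau91} F. Paulin, Outer automorphisms of hyperbolic groups and small actions on $\mathbb R$-trees, in \emph{Arboreal group theory}, Math. Sci. Res. Inst. Publ. 19, Springer, 1991, 331--343.

\bibitem[Pis95]{Pis95} G. Pisier, Projections from a von Neumann algebra onto a subalgebra, \emph{Bull. Soc. Math. France} \textbf{123} (1995), 139--153.

\bibitem[Pop06]{Pop06} S. Popa, Deformation and rigidity for group actions and von Neumann algebras, \emph{International Congress of Mathematicians}, Vol. I, Eur. Math. Soc., Z\"urich, 2007, 445--477.

\bibitem[Pro26]{Pro26} \emph{Property (T) groups with arbitrarily long direct product decompositions}, preprint, arXiv:2612.06551.

\bibitem[RS94]{RS94} E. Rips and Z. Sela, Structure and rigidity in hyperbolic groups. I, \emph{Geom. Funct. Anal.} \textbf{4} (1994), 337--371.

\bibitem[Suz26]{Suz26} Y. Suzuki, Examples of property (T) II$_1$ factors with nontrivial fundamental groups, arXiv:2612.11177.

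\bibitem[Zho26]{Zho26} S. Zhou, ICC property (T) groups without W$^*$-superrigidity, arXiv:2608.02327.

\bibitem[Zuk03]{Zuk03} A. \.Zuk, Property (T) and Kazhdan constants for discrete groups, \emph{Geom. Funct. Anal.} \textbf{13} (2003), 643--670.

\end{thebibliography}
\end{document}
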